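\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{define}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\Ha}{\mathcal H}
\newcommand{\Le}{\mathcal L}

\title{On the coarsening of grain boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the mean curvature flow of grain boundaries with infinitely many grains whose distribution is invariant under translations. In the plane we prove that a network which lacks orientational order at scale $R$ loses a definite fraction of its length within time $R^2$. Hence a flow can stop coarsening only by aligning its edges with three fixed directions, and an ergodic isotropic flow coarsens forever. In every dimension we prove that the boundary area per unit volume $e(t)$ satisfies $\int^\infty t^{-1/2}e(t)\,dt=\infty$ unless an infinite grain appears, and that this is optimal. In the plane, the parabolic law $e(t)\asymp t^{-1/2}$ holds whenever two correlation lengths remain at most of the order of the mean grain size. Solutions are constructed for arbitrary stationary initial data.
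\end{abstract}
\maketitle

\section{Introduction}
A polycrystal is a partition of $\R^{n+1}$ into grains, and in the model of Mullins \cite{Mu1} the boundaries between the grains move by their mean curvature. Small grains disappear and the others grow. Large simulations \cite{EES,MLMS} show that a disordered polycrystal coarsens without end, and that the boundary area per unit volume $e(t)$ decays like $t^{-1/2}$. This is the parabolic law of grain growth, proposed by Burke and Turnbull \cite{BT}. Its usual derivation \cite{Mu2} assumes that the structure is statistically self-similar.

Kim and Tonegawa \cite{KT} proved that the flow exists for all time, in the sense of Brakke \cite{Brakke}, when there are finitely many labelled grains. They point to coarsening as the typical behavior of their solutions, and they discuss infinitely many grains in \cite[Section 11.3]{KT}. Whether the flow does coarsen, and at what rate, has to our knowledge remained open. One difficulty is that coarsening is not universal, since a honeycomb does not move at all. A theorem must therefore identify what separates a disordered network from a honeycomb, and must follow this property through all topological changes.

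We show that in the plane one statistic decides the matter. Let $\theta$ be the angle of the tangent to the network. The edges at a triple junction meet at $120$ degrees, so $\psi=\exp(6i\theta)$ is continuous across junctions. Let $\omega(t,R)$ be the expected modulus of the integral of $\psi$ over the network per unit area, averaged on a disc of radius $R$. Then $\omega\le e$, with equality for a honeycomb. We call a random solution stationary if its law is invariant under translations of space. Our results are roughly as follows.

\begin{thm}\label{rough}
Every stationary initial partition with finite boundary area per unit volume has a stationary solution. Every stationary solution has the following properties.
\begin{itemize}
\item[(1)] If $n=1$, then for a.e.\ $t$ and all $R>0$,
\[
e(t+R^2)\le\Big(1-c\Big(1-\frac{\omega(t,R)}{e(t)}\Big)^2\Big)e(t).
\]
In particular $e(t)\to0$ if the solution is ergodic and isotropic.
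\item[(2)] For any $n$, $\int_1^\infty t^{-1/2}e(t)\,dt=\infty$ as long as the grains have finite volume. No stronger lower bound on $e$ holds in general.
\item[(3)] If $n=1$ and the correlation lengths of the orientation and of the grains are at most a constant times $1/e(t)$, then $c\,t^{-1/2}\le e(t)\le C\,t^{-1/2}$ for large $t$.
\end{itemize}
\end{thm}

The inequality in (1) needs no assumption on the geometry of the grains. It determines the limit of $e$, which equals the limiting amount of long-range orientational order. For Poisson--Voronoi initial data it leaves two possibilities: either the network coarsens completely, or the solution breaks the rotational symmetry of its initial law at a finite time. The second is impossible if the solution is unique. We do not prove uniqueness, and we do not verify the hypotheses of (2) and (3) for these data. Part (3) replaces self-similarity by bounds on two numbers, and we give a network with triple junctions that satisfies them.

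We now describe earlier work. The regularity of the planar flows of \cite{KT} is studied in \cite{KT2}. Stuvard and Tonegawa \cite{ST} showed that the grains can be made to move with the velocity of the Brakke flow, and Laux and Takasao \cite{LT} obtained multi-phase Brakke flows from an Allen--Cahn system. For the classical flow of networks see \cite{MNPS}. Bounds on the speed of coarsening go back to Kohn and Otto \cite{KO}, who treated models with a conserved order parameter; see also \cite{Kohn}. For grain growth, Elsey and Slep\v cev \cite{ES} proved such a bound for the modified flow in which the partition is constrained to be a Voronoi diagram. Self-similar solutions are known for a mean-field model \cite{HLN}, and Schweinhart \cite{Sch} formulated conjectures on the long-time statistics of the network flow. We know of no earlier bound, in either direction, for the unconstrained flow.

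Several ideas used below are due to others. The function $\psi$ is the bond-orientational order parameter of Nelson and Halperin \cite{NH}. Ilmanen, Neves and Schulze \cite{INS} observed and used the fact that $\theta$ modulo $\pi/3$ solves the heat equation on a moving network. Nanda, Newman and Stein \cite{NNS} combined ergodicity with symmetry to rule out fixation in the zero-temperature Ising model. The zigzags of Section 4 are the Petrie paths of graph theory. Our construction alternates motion with a length-reducing step, as in \cite{Brakke,KT}.

Section 2 fixes notation and Section 3 states the results. Section 4 proves a rigidity estimate for the orientation of a network. Sections 5 and 6 contain the upper and lower bounds on $e$. Solutions are constructed in Sections 7 and 8, examples are given in Section 9, and Section 10 contains further comments.

\section{Notation and preliminaries}
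\subsection{Basic notation}
We write $B_r(x)$ for a closed ball, $B_r:=B_r(0)$ and $Q:=[0,1]^{n+1}$. The Lebesgue and Hausdorff measures are $\Le^{n+1}$ and $\Ha^n$. For a varifold $V$, $\|V\|$ is the weight measure and $h$ is the generalized mean curvature. The varifold of a rectifiable set $\Gamma$ is $|\Gamma|$. For a measure $\mu$ we write $\mu(\xi)=\int\xi\,d\mu$. Expectation is denoted by $\E$.

\subsection{Brakke flow and its dissipation}
Let $\{V_t\}_{t\ge0}$ be $n$-varifolds in $\R^{n+1}$ with locally bounded mass, and put $d\mu:=d\|V_t\|\,dt$. The family is a Brakke flow if $V_t$ is integral for a.e.\ $t$, $h\in L^2_{loc}(\mu)$, and
\begin{equation}\label{brakke}
\|V_t\|(\xi(\cdot,t))\Big|_{t=t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(-\xi|h|^2+h\cdot\nabla\xi+\partial_t\xi\big)\,d\|V_t\|\,dt
\end{equation}
for $0\le t_1<t_2$ and nonnegative $\xi\in C^1_c$. By \eqref{brakke}, the formula
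\[
\D(\xi):=\int(\partial_t\xi+h\cdot\nabla\xi)\,d\mu,\qquad \xi\in C^1_c(\R^{n+1}\times(0,\infty)),
\]
defines a Radon measure $\D\ge|h|^2\mu$, which we call the dissipation. For a smooth flow, $\D=|h|^2\mu$.

\subsection{Networks}
\begin{define}\label{net}
A network $\Gamma$ is a graph with all vertices of degree three, together with a proper curve in $\R^2$ of class $W^{2,2}_{loc}$ for each edge. Edges may be closed or unbounded. They may also have length zero, in which case a unit tangent is assigned to them. We require that
\begin{itemize}
\item[(a)] each bounded set meets only finitely many edges;
\item[(b)] the three edge ends at a vertex have the same position, and their outgoing unit tangents add up to zero;
\item[(c)] whenever edges pass twice through a point, the two tangents there differ by a rotation through a multiple of $\pi/3$.
\end{itemize}
The network is regular if its edges are embedded, have positive length and meet only at common vertices.
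\end{define}
We denote the unit tangent by $T$, its angle by $\theta$ and the curvature by $k=\partial_s\theta$. Integrals over $\Gamma$ and the varifold $|\Gamma|$ count overlapping edges with multiplicity. The curvature vectors of overlapping edges agree almost everywhere on the overlap, so $|h|=|k|$ almost everywhere by (b). By (c),
\[
\psi:=\exp(6i\theta)
\]
is a well-defined function of position on $\Gamma$.

\subsection{Known results}
We use the following facts. The results behind (K2) and (K3) are local, and we apply them on flat tori.

(K1) \cite[Theorem A and Section 2]{ST}. Let $\Gamma\subset\R^{n+1}$ be compact and countably $n$-rectifiable with $\Ha^n(\Gamma)<\infty$. Let $\R^{n+1}\setminus\Gamma$ be divided into $N\ge2$ non-empty open sets $E_i$. Then there are a Brakke flow starting from $|\Gamma|$ and partitions $\{E_i(t)\}$ starting from $\{E_i\}$ such that $|\nabla\chi_{E_i(t)}|\le\|V_t\|$ and $\partial_t\chi_{E_i}=(h\cdot\nu_i)\,|\nabla\chi_{E_i(t)}|\,dt$, where $\nu_i$ is the outer normal. The flow stays in the convex hull of $\Gamma$ \cite[Chapter 3]{Brakke}.

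(K2) \cite{Morgan}, \cite[Chapter 30]{Maggi}. Suppose a partition of a closed surface into finitely many sets minimizes the length of the interface plus the integrals of given smooth functions over the sets. Then the interface consists of finitely many smooth curves meeting in threes at $120$ degrees.

(K3) A compact regular network with smooth edges has a unique flow by curvature for a short time. It is smooth for $t>0$ and continuous in $C^1$ at $t=0$. It continues as long as the curvature is bounded and the lengths of the edges are bounded below \cite{GMP,MNPS}. Both bounds hold as long as the Gaussian density ratios at all small scales are at most $1.51$, which is less than the density $1.520\ldots$ of a shrinking circle \cite[Theorem 1.3 and Remarks 1.4]{INS}.

\section{Main results}
\subsection{Notion of solution}
To allow infinitely many grains we give each grain a label in $[0,1]$. The grains at time $t$ are the level sets of a function $u(\cdot,t)$.

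\begin{define}
A grain flow is a Brakke flow $\{V_t\}$ together with a measurable function $u:\R^{n+1}\times(0,\infty)\to[0,1]$ such that, for every continuous $g:[0,1]\to[0,1]$ and every $\xi\in C^1_c(\R^{n+1}\times(0,\infty))$,
\begin{gather}
|\nabla g(u(\cdot,t))|\le\|V_t\|\quad\text{for a.e. }t,\tag{G1}\\
\Big|\int g(u)\,\partial_t\xi\,dx\,dt\Big|\le\big(\mu(|\xi|)\,\D(|\xi|)\big)^{1/2}.\tag{G2}
\end{gather}
\end{define}
Condition (G1) says that the grain boundaries lie in the support of the flow, and (G2) says that their motion is paid for by dissipation. In the plane we ask for two more properties. Fix once and for all a constant $c_0\ge1000$.

\begin{define}
A network flow is a grain flow with $n=1$ such that
\begin{gather}
V_t\text{ is the varifold of a network for a.e. }t,\tag{N1}\\
\Big|\int\psi\,\partial_t\xi\,d\mu\Big|\le c_0\,\D(|\xi|)+6\big(\mu(|\nabla\xi|)\,\D(|\nabla\xi|)\big)^{1/2}\tag{N2}
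\end{gather}
for every $\xi\in C^1_c(\R^2\times(0,\infty))$.
\end{define}
Classical flows of networks satisfy all four conditions; for (N2) see Lemma \ref{identity}. Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $n$ and $c_0$.

A random flow is \emph{stationary} if its law is invariant under translations of $\R^{n+1}$ and
\[
e(t):=\E\,\|V_t\|(Q)
\]
is bounded. By Lemma \ref{mean} we may take $e$ to be nonincreasing and right-continuous, and we put $e(\infty):=\lim_{t\to\infty}e(t)$. The number $1/e(t)$ measures the mean grain size. The flow is \emph{ergodic} if translation-invariant events have probability $0$ or $1$.

\begin{thm}\label{exist}
Let $\Gamma_0\subset\R^{n+1}$ be a random closed countably $n$-rectifiable set, and let $u_0$ be a random function with values in $[0,1]$ which is locally constant off $\Gamma_0$. Suppose that the law of $(\Gamma_0,u_0)$ is invariant under translations and that $\E\,\Ha^n(\Gamma_0\cap Q)<\infty$. Then, on a suitable probability space, there is a stationary grain flow with $V_0=|\Gamma_0|$ and $u(\cdot,t)\to u_0$ in $L^1_{loc}$ as $t\to0$. If $n=1$, it is a network flow.
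\end{thm}

\subsection{Coarsening in the plane}
Fix a smooth radial $\zeta\ge0$ supported in $B_1$ with $\int\zeta=1$, and put $\zeta_R(x):=R^{-2}\zeta(x/R)$. For a stationary network flow define
\[
\Psi_t:=\psi\,\|V_t\|,\qquad\omega(t,R):=\E\,|\Psi_t(\zeta_R)|\le e(t).
\]
By the mean ergodic theorem, $\Psi_t(\zeta_R)$ converges in $L^1$ as $R\to\infty$ to a translation-invariant random variable $m(t)\in\mathbb C$. It measures long-range orientational order.

\begin{thm}\label{main}
For every stationary network flow, a.e.\ $s>0$ and all $R>0$,
\begin{equation}\label{key}
\big(e(s)-\omega(s,R)\big)^2\le C\,e(s)\big(e(s)-e(s+R^2)\big).
\end{equation}
Moreover, as $t\to\infty$ outside a null set, $m(t)$ converges in $L^1$ to a limit $m(\infty)$, and
\begin{equation}\label{limit}
e(\infty)=\E\,|m(\infty)|.
\end{equation}
\end{thm}
Identity \eqref{limit} says that the length which is never lost ends up parallel to three fixed directions.

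\begin{cor}\label{iso}
Suppose that a stationary network flow is ergodic, and that its law is invariant under one rotation whose angle is not a multiple of $\pi/3$. Then $e(t)\to0$.

In particular, let the initial datum be ergodic and isotropic, for example a Poisson--Voronoi tessellation with independent labels. If the network flow starting from it is almost surely unique, then $e(t)\to0$.
\end{cor}

\subsection{The rate of coarsening}
For a stationary grain flow let
\[
p(t,R):=\frac1{\Le^{n+1}(B_R)}\,\E\int_Q\int_{B_R}\chi_{\{u(x+z,t)\ne u(x,t)\}}\,dz\,dx
\]
be the probability that two points within distance $R$ lie in different grains. Define the correlation lengths of the grains and, for a network flow, of the orientation by
\[
\ell_g(t):=\inf\{R>0:p(t,R)\ge\tfrac12\},\qquad\ell_o(t):=\inf\{R>0:\omega(t,R)\le\tfrac12e(t)\}.
\]
If all grains have finite volume at time $t$, then $p(t,R)\to1$ as $R\to\infty$, and so $\ell_g(t)<\infty$.

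\begin{thm}\label{speed}
Let $n\ge1$. If a stationary grain flow has $\ell_g(s)<\infty$ for arbitrarily large $s$, then
\begin{equation}\label{test}
\int_1^\infty t^{-1/2}e(t)\,dt=\infty.
\end{equation}
Conversely, let $\beta:[1,\infty)\to(0,1]$ be nonincreasing with $\int_1^\infty\beta(t)t^{-1}dt=\infty$. Then there is a stationary grain flow, which is a network flow if $n=1$, with bounded grains and $e(t)\le C\beta(t)t^{-1/2}$ for $t\ge1$.
\end{thm}

\begin{thm}\label{law}
Let $K\ge1$ and $t_0>0$.
\begin{itemize}
\item[(1)] Suppose a stationary network flow has $\ell_o(t)\le K/e(t)$ for a.e.\ $t\ge t_0$. Then $e(t)\le CK(t-t_0)^{-1/2}$ for $t>t_0$.
\item[(2)] Suppose instead that $\ell_o(t)\le K\sqrt t$ for a.e.\ $t\ge t_0$. Then $e(t)=O(t^{-\alpha})$, where $\alpha=c/\log(1+K^2)$.
\item[(3)] Suppose a stationary grain flow, in any dimension, has $e(t)>0$ and $\ell_g(t)\le K/e(t)$ for all $t\ge t_0$. Then $e(t)\ge cK^{-2}t^{-1/2}$ for all large $t$.
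\end{itemize}
\end{thm}
Parts (1) and (3) together give the parabolic law.

\subsection{Outline of the proof}
Two estimates combine to give \eqref{key}. The first is static. Through each point of a network run paths which turn alternately left and right. If the curvature is small, they travel almost in a fixed cone, and $\psi$ is almost constant along them. Paths issuing from nearby points with different orientations are forced to meet, and at a meeting point the values of $\psi$ agree. So a network which dissipates slowly on the time scale $R^2$ is ordered at scale $R$.

The second estimate is (N2). It says that the average of $\psi$ at scale $R$ cannot change within time $R^2$ unless length is dissipated. A network which starts disordered therefore cannot reach a slow state without losing a fraction of its length.

For existence, the point is to preserve (N2) through topological changes. We alternate the classical flow with a minimization in which every added or removed piece of boundary is charged a small fixed price. Any change in $\Psi$ is then bounded by the loss of length.

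\section{Rigidity of the orientation}
Let $\Gamma$ be a network. A \emph{zigzag} is a path in $\Gamma$ which never reverses and which turns alternately left and right at successive vertices. A zigzag is determined by a point inside an edge of positive length, a direction along that edge and the side of the first turn. Thus four zigzags issue from each such point.

The rule is reversible. By Definition \ref{net}(a), a zigzag therefore cannot be trapped among edges of length zero, and it continues for all arclength. Moving a fixed distance along zigzags is a bijection of the set of triples (point, direction, side), up to null sets, and it preserves arclength.

Each turn rotates the tangent by $\pm\pi/3$. Hence, if a zigzag starts with tangent $T$ and turns first to the left,
\begin{equation}\label{cone}
\text{its tangent stays within an angle $\textstyle\int|k|\,ds$ of $T$ or of $\exp(i\pi/3)\,T$.}
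\end{equation}
The same holds with $\exp(-i\pi/3)$ if the first turn is to the right. Along a zigzag, $\psi$ is continuous and $|\partial_s\psi|=6|k|$.

For $S>0$, let $\tau_S(x)$ be the sum of $\int|k|\,ds$ over the four zigzags of length $S$ issuing from $x$. By the Cauchy--Schwarz inequality and the invariance of arclength,
\begin{equation}\label{transport}
\int_{\Gamma\cap B_M}\tau_S^2\,ds\le16S^2\int_{\Gamma\cap B_{M+S}}k^2\,ds\qquad\text{for all }M>0.
\end{equation}

\begin{lemma}\label{rigid}
If $x$ and $y$ lie inside edges of positive length, then
\[
|\psi(x)-\psi(y)|\le C\Big(\frac{|x-y|}S+\tau_S(x)+\tau_S(y)\Big).
\]
\end{lemma}
{\it Proof}. Let $\delta$ be the quantity in parentheses. We may assume $\delta\le10^{-3}$. Choose coordinates $(z_1,z_2)$ with $x=0$ and $T(x)=(1,0)$.

By \eqref{cone}, the two zigzags from $x$ which first turn upward, one in each direction, contain the graph of a continuous function $f_+$ on $[-S/3,S/3]$. The other two contain the graph of a function $f_-$. We have
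\[
f_+\ge-\delta S,\qquad f_-\le\delta S,\qquad|f_\pm(z_1)|\le2|z_1|.
\]
Let $Y$ be the union of the four zigzags of length $S/4$ from $y$. It is connected and lies in the strip $|z_1|<S/3$. If $Y$ meets one of the two graphs, then Definition \ref{net}(c) gives $|\psi(x)-\psi(y)|\le6\delta$. So assume that it meets neither.

We claim that for any unit vector $v$,
\begin{equation}\label{half}
z\cdot v\ge-\delta S\ \text{ for all }z\in Y\quad\Longrightarrow\quad|T(y)\cdot v|\le18\delta.
\end{equation}
Choose the sign of $T=T(y)$ so that $T\cdot v\le0$. Choose the unit normal $N$ at $y$ so that $N\cdot v\le0$. Consider the zigzag which starts in the direction $T$ and turns first toward $N$. By \eqref{cone}, its tangent has scalar product at most $\delta-\frac12|T\cdot v|$ with $v$. Its endpoint $z$ satisfies $(z-y)\cdot v\ge-2\delta S$. Hence $\frac S4(\delta-\frac12|T\cdot v|)\ge-2\delta S$, which proves \eqref{half}.

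Since $Y$ is connected, there are three cases. If $Y$ lies above the graph of $f_+$ or below the graph of $f_-$, we apply \eqref{half} with $v=(0,\pm1)$. It shows that $T(y)$ is within $C\delta$ of $\pm(1,0)$, and the lemma follows.

Otherwise $f_-(z_1)<z_2<f_+(z_1)$ on $Y$. Then $z_1\ne0$ on $Y$, and after a reflection $Y\subset\{|z_2|\le2z_1\}$. Now \eqref{half} applies to both vectors $v=(2,\pm1)/\sqrt5$. This is impossible, because a unit vector has a scalar product of modulus at least $1/\sqrt5$ with one of them.
\hfill{$\Box$}

\begin{prop}\label{loj}
Let $V$ be a random varifold which is almost surely a network and whose law is invariant under translations. Suppose that $e:=\E\|V\|(Q)$ and $D:=\E\int_Q|h|^2d\|V\|$ are finite, and put $\Psi:=\psi\|V\|$. Then for all $R>0$,
\[
e-\E\,|\Psi(\zeta_R)|\le CR\sqrt{eD}.
\]
\end{prop}
{\it Proof}. Fix $S>0$ and $z\in\R^2$. Write $\phi:=\zeta_R(\cdot-z)$ and $a:=\|V\|(\phi)$. By Lemma \ref{rigid},
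\[
a^2-|\Psi(\phi)|^2=\frac12\int_\Gamma\int_\Gamma|\psi(x)-\psi(y)|^2\phi(x)\phi(y)\le Ca\int_\Gamma\Big(\frac{R^2}{S^2}+\tau_S^2\Big)\phi.
\]
The left side is at least $a(a-|\Psi(\phi)|)$. Divide by $a$, integrate over $z\in B_M$ and use \eqref{transport}. This gives
\[
\int_{B_M}\big(\|V\|(\phi)-|\Psi(\phi)|\big)\,dz\le C\frac{R^2}{S^2}\|V\|(B_{M+R})+CS^2\int_{B_{M+R+S}}|h|^2\,d\|V\|.
\]
Take expectations, divide by $\Le^2(B_M)$ and let $M\to\infty$. We obtain
\[
e-\E|\Psi(\zeta_R)|\le C(eR^2S^{-2}+DS^2).
\]
Minimizing over $S$ proves the claim.
\hfill{$\Box$}

\medskip
Zigzags also give the compactness needed in Section 8. A closely related result is proved in \cite{KT2}.

\begin{lemma}\label{compact}
Let $\Gamma_j$ be regular networks with $\sup_j\int_{\Gamma_j\cap B_M}(1+k^2)\,ds<\infty$ for each $M$. If $|\Gamma_j|\to V$, then $V$ is the varifold of a network.
\end{lemma}
{\it Proof}. We work in a fixed bounded region. A zigzag arc with $\int|k|\le1/100$ is injective by \eqref{cone}. By the Cauchy--Schwarz inequality it follows that every sufficiently short zigzag arc of length $S$ has $\int|k|\le C'\sqrt S$, with $C'$ independent of $j$. Lemma \ref{rigid} then shows that the functions $\psi$ on $\Gamma_j$ are equicontinuous with respect to the Euclidean distance.

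Next we bound the number of vertices. Choose $r$ so that $C'\sqrt{10r}\le1/100$. Consider concentric discs $B_r\subset B_{2r}$. Call a maximal unoriented zigzag arc in $B_{2r}$ a strand if it meets $B_r$. By \eqref{cone}, a strand has length between $r$ and $5r$. Each point inside an edge lies on at most two strands. So the number of strands is bounded independently of $j$.

Three different strands pass through each vertex in $B_r$, and any two of them share an edge there. We claim that two strands share at most one edge. Take a shared edge to be horizontal. Then the strands are graphs of functions $f_1$ and $f_2$, whose tangent angles are close to $\{0,\pi/3\}$ and to $\{0,-\pi/3\}$ respectively. Since $\Gamma_j$ is regular, the strands meet only along shared edges, and all of these are nearly horizontal. Across each shared edge $f_1-f_2$ passes from negative to positive values. This can happen only once, which proves the claim. Hence the number of vertices in $B_r$ is at most the square of the number of strands.

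The number of edges meeting $B_r$ is now bounded as well. Along a subsequence, the edges converge locally in $C^1$ and weakly in $W^{2,2}$, or shrink to points with converging tangents, and their incidences become constant on each bounded set. The limit satisfies (a) and (b) of Definition \ref{net}. It satisfies (c) by the equicontinuity of $\psi$.
\hfill{$\Box$}

\section{Upper bounds for the length}
\begin{lemma}\label{mean}
For a stationary grain flow, $e$ agrees almost everywhere with a nonincreasing right-continuous function, and $\E\,\D=\Le^{n+1}\otimes(-de)$. In particular, $D(t):=\E\int_Q|h|^2\,d\|V_t\|$ satisfies
\begin{equation}\label{diss}
D(t)\,dt\le-de.
\end{equation}
\end{lemma}
{\it Proof}. For $\xi\in C^2_c$, the integral $\int h\cdot\nabla\xi\,d\|V_t\|$ equals $-\int P\cdot\nabla^2\xi\,dV_t(x,P)$, where $P$ is the projection onto the tangent plane. By stationarity its expectation is the integral over $\R^{n+1}$ of $\nabla^2\xi$ against a constant matrix, and this vanishes. Hence $\E\,\D(\xi)=\int e(t)\,\partial_t\xi\,dx\,dt$. The claims follow from $\D\ge|h|^2\mu\ge0$.
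\hfill{$\Box$}

\medskip
By Proposition \ref{loj}, a stationary network flow satisfies
\begin{equation}\label{static}
e(t)-\omega(t,R)\le CR\sqrt{e(t)D(t)}\qquad\text{for a.e. $t$ and all }R.
\end{equation}

{\it Proof of Theorem \ref{main}}. In (N2) take $\xi(x,t')=\zeta_R(x)\chi(t')$, and let $\chi$ approach the indicator function of $[s,t]$. Take expectations, and use the Cauchy--Schwarz inequality and Lemma \ref{mean}. Since $\int|\nabla\zeta_R|=C/R$, we obtain
\begin{equation}\label{dynamic}
\E\,|\Psi_t(\zeta_R)-\Psi_s(\zeta_R)|\le c_0\big(e(s)-e(t)\big)+\frac{C\sqrt{t-s}}R\sqrt{e(s)\big(e(s)-e(t)\big)}
\end{equation}
for all $s<t$ outside a null set. The null set can be chosen independently of $R$, by treating rational $R$ first.

Put $\Delta:=e(s)-e(s+R^2)$. By \eqref{diss}, there is $t\in(s,s+R^2)$ outside the null sets with $D(t)\le\Delta/R^2$. By \eqref{static}, \eqref{dynamic} and $\Delta\le e(s)$,
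\[
\begin{split}
e(s)-\omega(s,R)&\le\big(e(s)-e(t)\big)+\big(e(t)-\omega(t,R)\big)+|\omega(t,R)-\omega(s,R)|\\
&\le C\sqrt{e(s)\Delta}.
\end{split}
\]
This is \eqref{key}.

Letting $R\to\infty$ in \eqref{dynamic} gives $\E|m(t)-m(s)|\le c_0(e(s)-e(t))$, so $m(t)$ converges in $L^1$. Letting $R\to\infty$ in \eqref{key} gives
\begin{equation}\label{order}
\big(e(s)-\E|m(s)|\big)^2\le C\,e(s)\big(e(s)-e(\infty)\big).
\end{equation}
The right side tends to zero as $s\to\infty$, which proves \eqref{limit}.
\hfill{$\Box$}

\medskip
{\it Proof of Corollary \ref{iso}}. By ergodicity, $m(t)$ is a constant. A rotation through $\gamma$ multiplies it by $\exp(6i\gamma)\ne1$, so $m(t)=0$. Now use \eqref{limit}.

If the flow is almost surely unique, then the solution of Theorem \ref{exist} is a measurable function of its initial datum. The class of network flows is invariant under translations and rotations, so this function commutes with them. The solution is therefore ergodic and isotropic.
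\hfill{$\Box$}

\medskip
{\it Proof of Theorem \ref{law}(1) and (2)}. By \eqref{static}, we have $D(t)\ge c\,e(t)/\ell_o(t)^2$ for a.e.\ $t$ with $e(t)>0$. In case (1) this gives $D\ge cK^{-2}e^3$. By \eqref{diss}, $e^{-2}$ then grows at a rate of at least $2cK^{-2}$, which proves (1).

By \eqref{key} and the right-continuity of $e$, we have $e(t+\ell_o(t)^2)\le(1-c)e(t)$ for a.e.\ $t$. In case (2) this gives $e((1+K^2)t)\le(1-c)e(t)$, and iteration proves (2).
\hfill{$\Box$}

\section{Lower bounds for the area}
In this section $n$ is arbitrary. By (G2), the distribution $\partial_tg(u)$ is a measure, and its total variation on a Borel set $A$ is at most $(\mu(A)\D(A))^{1/2}$. In particular we may assume that $t\mapsto u(\cdot,t)$ is continuous in $L^1_{loc}$. Let
\[
d(s,t):=\E\,\Le^{n+1}\big(\{x\in Q:u(x,s)\ne u(x,t)\}\big).
\]
This is the probability that a point lies in different grains at times $s$ and $t$. It satisfies the triangle inequality.

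\begin{lemma}
For $0<s<t$ and $R>0$,
\begin{equation}\label{sweep}
d(s,t)\le3\sqrt{t-s}\,e(s),\qquad p(s,R)\le3R\,e(t)+2d(s,t).
\end{equation}
\end{lemma}
{\it Proof}. Let $g:[0,1]\to[0,1]$ be continuous. By (G2), Lemma \ref{mean} and the Cauchy--Schwarz inequality,
\[
\E\int_Q|g(u(x,t))-g(u(x,s))|\,dx\le\sqrt{t-s}\,e(s).
\]
By (G1) and stationarity,
\[
\E\int_Q|g(u(x+z,t))-g(u(x,t))|\,dx\le|z|\,e(t).
\]
The second estimate holds first for a.e.\ $t$, and then for all $t$ by right-continuity.

Now take $g(a)=\frac12(1+\cos(\lambda a+\gamma))$. Average over $\gamma\in[0,2\pi]$ and $\lambda\in[0,L]$, and let $L\to\infty$. For $a\ne b$, the average of $|g(a)-g(b)|$ tends to $4/\pi^2>1/3$. Fatou's lemma gives the first inequality in \eqref{sweep}, and also $p(t,R)\le3R\,e(t)$.

If two points lie in different grains at time $s$, then either they do so at time $t$, or one of them has changed its grain. This gives the second inequality.
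\hfill{$\Box$}

\medskip
{\it Proof of \eqref{test}}. Suppose that the integral is finite. Then $e(t)\to0$. Let $s$ be large with $\ell_g(s)<\infty$, and choose $R$ with $p(s,R)\ge\frac12$. Take $t=2^js$ in \eqref{sweep} and let $j\to\infty$. We get
\[
\frac14\le\sum_{j\ge0}d(2^js,2^{j+1}s)\le3\sum_{j\ge0}\sqrt{2^js}\,e(2^js)\le C\int_{s/2}^\infty t^{-1/2}e(t)\,dt.
\]
The right side tends to zero as $s\to\infty$, a contradiction.
\hfill{$\Box$}

\medskip
{\it Proof of Theorem \ref{law}(3)}. For $t>s\ge t_0$, \eqref{sweep} gives
\[
\frac12\le3K\frac{e(t)}{e(s)}+6\sqrt{t-s}\,e(s).
\]
Define $t_{j+1}:=t_j+(24e(t_j))^{-2}$. Then $t_j\to\infty$ and $e(t_{j+1})\ge e(t_j)/(12K)$. Let $t\in[t_j,t_{j+1}]$ with $j\ge1$. Then $e(t)\ge(12K)^{-2}e(t_{j-1})$ and $t\ge(24e(t_{j-1}))^{-2}$. Eliminating $e(t_{j-1})$ proves the claim.
\hfill{$\Box$}

\section{Construction of approximate flows}
In this section $n=1$. The first lemma is a form of the evolution equation for $\theta$ in \cite[Section 3]{INS}.

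\begin{lemma}\label{identity}
For a smooth flow of regular networks $\Gamma_t$ and a test function $\xi$,
\[
\frac d{dt}\int_{\Gamma_t}\xi\psi\,ds=\int_{\Gamma_t}\psi\big(\partial_t\xi+h\cdot\nabla\xi-6ik\,\partial_s\xi+35\,\xi k^2\big)\,ds.
\]
In particular, {\rm(N2)} holds with $35$ in place of $c_0$.
\end{lemma}
{\it Proof}. Under normal motion, $\partial_t(ds)=-k^2ds$ and $\partial_t\theta=\partial_sk$. Hence $\partial_t\psi=6i\psi\,\partial_sk$. Integration by parts turns $\int6i\xi\psi\,\partial_sk$ into $\int\psi(-6ik\,\partial_s\xi+36\,\xi k^2)$.

It remains to check the terms at a vertex. Let $X$ be its velocity, and orient the three edges away from it, with tangents $T_a$ and normals $N_a$. The motion of the endpoints contributes $-\xi\psi\sum_aX\cdot T_a$. The integration by parts contributes $-6i\xi\psi\sum_ak_a$, and $k_a=X\cdot N_a$. Both sums vanish because $\sum_aT_a=0$.
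\hfill{$\Box$}

\medskip
Let $\T:=\R^2/L\mathbb Z^2$ with $L\ge1$, and put $\eta:=10^{-3}$. For a $BV$ function $v$ with finitely many values, $J_v$ denotes the jump set.

\begin{lemma}\label{surgery}
There is an absolute constant $c_1>0$ with the following property. Let $\Lambda\ge1$, let $\Gamma\subset\T$ be closed and countably $1$-rectifiable with finite length, and let $u$ be a function with finitely many values which is locally constant off $\Gamma$. Then there are $BV$ functions $v$ and $v_i$, $i\in\mathbb N$, taking only values of $u$, such that:
\begin{itemize}
\item[(1)] for every nonnegative $\xi\in C^1(\T)$,
\[
\int_{J_v}\xi\,d\Ha^1+\eta\int_{J_v\triangle\Gamma}\xi\,d\Ha^1+\Lambda\int_{\{v\ne u\}}\xi\,dx\le\int_\Gamma\xi\,d\Ha^1+2\int_{\{v\ne u\}}|\nabla\xi|\,dx;
\]
\item[(2)] $v_i\to v$ in $L^1$, and $|J_{v_i}|\to|J_v|$ as varifolds;
\item[(3)] $J_{v_i}$ is a regular network whose smooth flow exists on $[0,c_1\Lambda^{-2}]$.
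\end{itemize}
\end{lemma}
{\it Proof}. Let $w:=1-\eta$ on $\Gamma$ and $w:=1+\eta$ elsewhere. Among $BV$ functions taking only values of $u$, consider
\[
F(v):=\int_{J_v}w\,d\Ha^1+\Lambda\,\Le^2(\{v\ne u\}).
\]
Since $w$ is lower semicontinuous, there are smooth functions $w_i\ge1-\eta$ increasing to $w$. For each value $a$ of $u$, choose smooth functions $b_{i,a}:\T\to[0,\Lambda]$ converging in $L^1$ to $\Lambda\chi_{\{u\ne a\}}$. Let $v_i$ minimize
\[
F_i(v):=\int_{J_v}w_i\,d\Ha^1+\int_\T b_{i,v(x)}(x)\,dx.
\]
By (K2), applied in the metric $w_i^2\,dx^2$, the set $J_{v_i}$ is a regular network with smooth edges.

{\it Proof of (2)}. A subsequence of $v_i$ converges in $L^1$ to some $v$. By lower semicontinuity and the monotonicity of $w_i$,
\[
\begin{gathered}
\liminf_{i\to\infty}\Ha^1(J_{v_i})\ge\Ha^1(J_v),\\
\liminf_{i\to\infty}\int_{J_{v_i}}(w_i-1+\eta)\,d\Ha^1\ge\int_{J_v}(w-1+\eta)\,d\Ha^1.
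\end{gathered}
\]
On the other hand, $\limsup F_i(v_i)\le\lim F_i(v')=F(v')$ for every competitor $v'$. Hence $v$ minimizes $F$, and $\Ha^1(J_{v_i})\to\Ha^1(J_v)$. The perimeter of each level set then converges, and (2) follows from Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP}.

{\it Proof of (1)}. Let $U:=\{\xi>\lambda\}$. Compare $v$ with the function equal to $u$ in $U$ and to $v$ elsewhere. For a.e.\ $\lambda>0$ we get
\[
\int_{J_v\cap U}w\,d\Ha^1+\Lambda\,\Le^2(\{v\ne u\}\cap U)\le(1-\eta)\Ha^1(\Gamma\cap U)+2\Ha^1(\{v\ne u\}\cap\partial U).
\]
The first integral equals $\Ha^1(J_v\cap U)+\eta\Ha^1((J_v\triangle\Gamma)\cap U)-\eta\Ha^1(\Gamma\cap U)$. Integrating in $\lambda$ with the coarea formula gives (1).

{\it Proof of (3)}. Fix $i$ and a center $x$, and let $r\le r_1:=(4000\Lambda)^{-1}$. Put $y(r):=\Ha^1(J_{v_i}\cap B_r(x))/r$, and let $N(r)$ be the number of points of $J_{v_i}$ on $\partial B_r(x)$. If a competitor agrees with $v_i$ outside $B_r(x)$ and has length $\ell r$ in it, then minimality gives
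\[
y(r)\le\frac{1+\eta}{1-\eta}\,\ell+\frac{\pi\Lambda r}{1-\eta}\le1.0021\,\ell+0.001.
\]
For a.e.\ $r$ we use three competitors. Filling the disc with one value gives $\ell\le2\pi$. Extending the boundary values radially gives $\ell\le N$. If $N\ge4$, two adjacent radii form an angle of at most $\pi/2$. Replacing them by the Steiner tree of their three endpoints gives $\ell\le N-2+2\sin(5\pi/12)\le N-0.06$.

It follows that, for a.e.\ $r\le r_1$, we have $y\le6.3$, and either $y\le3.01$ or $y\le N-0.04$. By the coarea inequality, $ry'\ge N-y$ in the sense of distributions. So once $y$ exceeds $3.01$, it increases at a rate of at least $0.04$ with respect to $\log r$. Since $y\le6.3$, we conclude that $y(r)\le3.01$ for all $r\le\exp(-100)\,r_1$.

By covering, the periodic lift of $J_{v_i}$ has length at most $C\Lambda r^2$ in any disc of larger radius $r$. Hence its Gaussian density ratios are at most $1.51$ at all scales up to $\sqrt{2c_1}/\Lambda$, if $c_1$ is small. By Huisken's monotonicity formula, the flow satisfies the same bound at scales up to $\sqrt{c_1}/\Lambda$ for as long as $t\le c_1\Lambda^{-2}$. In particular it stays embedded, and (K3) gives (3).
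\hfill{$\Box$}

\section{Existence of stationary solutions}
We prove Theorem \ref{exist}. For $j\in\mathbb N$ let $\Gamma^j:=(\Gamma_0\cap[0,j]^{n+1})\cup\partial[0,j]^{n+1}$. Change $u_0$ to $0$ on all but finitely many components of $[0,j]^{n+1}\setminus\Gamma^j$, in such a way that the changed volume is at most $1/j$. This gives a function $u_0^j$ with finitely many values.

\subsection{Periodic approximations}
Suppose first that $n=1$. Regard $(\Gamma^j,u_0^j)$ as data on the torus of side $j$, and put $\Lambda:=j$ and $t_l:=l\,c_1j^{-2}$ for $l\ge0$. At time $t_l$, apply Lemma \ref{surgery} to the current pair $(\Gamma,u)$ and replace it by $(J_{v_i},v_i)$. We take $i$ so large that $\Le^2(\{v_i\ne v\})$ and the bounded Lipschitz distance between $|J_{v_i}|$ and $|J_v|$ are at most $2^{-l}/j$. Then run the smooth flow until $t_{l+1}$, carrying the labels along.

Call the result $(V^j,u^j)$, with $V_0^j:=|\Gamma^j|$ and $d\mu_j:=d\|V_t^j\|dt$. With $\Gamma$, $u$ and $v$ as in the step at time $t_l$, define
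\[
\D_j:=|h|^2\mu_j+\eta\sum_l\Ha^1\lfloor_{J_v\triangle\Gamma}\otimes\,\delta_{t_l},\qquad
\sigma_j:=\sum_l\Le^2\lfloor_{\{v\ne u\}}\otimes\,\delta_{t_l}.
\]
Take $\xi=1$ in Lemma \ref{surgery}(1). It shows that the length at each time, the total mass of $\D_j$ and $j$ times the total mass of $\sigma_j$ are all at most $\Ha^1(\Gamma^j)+2$.

Extend everything periodically to the plane. For a fixed compactly supported test function $\xi$ and large $j$, we have the following three inequalities. If $\xi\ge0$, and $s_1<s_2$ are not among the $t_l$ or $s_1=0$, then
\begin{equation}\label{a1}
\begin{split}
\|V_t^j\|(\xi)\Big|_{t=s_1}^{s_2}+\int_{\{s_1\le t\le s_2\}}\xi\,d\D_j\le{}&\int_{\{s_1\le t\le s_2\}}(\partial_t\xi+h\cdot\nabla\xi)\,d\mu_j\\
&+2\sigma_j(|\nabla\xi|)+C_\xi/j.
\end{split}
\end{equation}
For continuous $g:[0,1]\to[0,1]$,
\begin{equation}\label{a2}
\begin{split}
\Big|\int g(u^j)\,\partial_t\xi\,dx\,dt+\int g(u_0^j)\,\xi(\cdot,0)\,dx\Big|\le{}&\big(\mu_j(|\xi|)\D_j(|\xi|)\big)^{1/2}\\
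&+\sigma_j(|\xi|)+C_\xi/j.
\end{split}
\end{equation}
If $\xi$ is supported in $t>0$, then
\begin{equation}\label{a3}
\Big|\int\psi\,\partial_t\xi\,d\mu_j\Big|\le\eta^{-1}\D_j(|\xi|)+6\big(\mu_j(|\nabla\xi|)\D_j(|\nabla\xi|)\big)^{1/2}+C_\xi/j.
\end{equation}
Between the times $t_l$, these follow from the smooth motion and Lemma \ref{identity}. At the times $t_l$, \eqref{a1} follows from Lemma \ref{surgery}(1), and \eqref{a2} from the definition of $\sigma_j$. For \eqref{a3}, note that $J_v$ and $\Gamma$ have the same tangent almost everywhere on their intersection. So replacing $\Gamma$ by $J_v$ changes $\psi\|V\|$ by a measure of total variation $\Ha^1\lfloor_{J_v\triangle\Gamma}$. Finally, (G1) holds for $(V^j,u^j)$.

If $n\ge2$, apply (K1) to $\Gamma^j$, using the level sets of $u_0^j$ and the exterior of the cube. Give the exterior the label $0$. The flow stays in the cube, so we may repeat it periodically with period $j+1$. It satisfies (G1), \eqref{a1} and \eqref{a2} with $\D_j:=|h|^2\mu_j$ and $\sigma_j:=0$.

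\subsection{Passage to the limit}
Translate the $j$-th flow by an independent vector, uniformly distributed in a period cell. Its law is then invariant under translations. Per unit volume, the expected masses of $\|V_t^j\|$ and $\D_j$ are at most $\E\,\Ha^n(\Gamma_0\cap Q)+o(1)$, and that of $\sigma_j$ tends to zero. The initial data converge in law to $(|\Gamma_0|,u_0)$. By (G1) and \eqref{a2}, the functions $u^j$ are tight in $L^1_{loc}$.

By the theorems of Prokhorov and Skorokhod, we may pass to a subsequence and assume that the following holds almost surely. The initial data converge, $u^j\to u$ in $L^1_{loc}$, the measures $V_t^j\,dt$ converge vaguely, $\D_j\to\D'$, and $\sigma_j\to0$. The limit is invariant in law under translations.

Fix a sample for which this holds. Inequality \eqref{a1} is Brakke's inequality up to errors which tend to zero. Such errors do not affect the proof of the compactness theorem for integral Brakke flows \cite[Section 7]{Ilm}. Thus a further subsequence converges to a Brakke flow $\{V_t\}$ with $V_0=|\Gamma_0|$, and $V_t\,dt$ is the vague limit above. For a.e.\ $t$, there is a subsequence along which $\int|h|^2d\|V_t^j\|$ is locally bounded and $V_t^j\to V_t$. If $n=1$, Lemma \ref{compact} gives (N1).

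For $\xi\in C^2_c$, the term $\int h\cdot\nabla\xi\,d\mu_j$ is a first variation, so it passes to the limit. Hence \eqref{a1} gives $\D'\le\D$. Condition (G1) follows by lower semicontinuity. Inequality \eqref{a2} gives (G2) and the initial condition for $u$. Since $\psi$ is a continuous function of the tangent line and $\eta^{-1}\le c_0$, \eqref{a3} gives (N2). Finally, $e$ is bounded by Fatou's lemma. This proves Theorem \ref{exist}.
\hfill{$\Box$}

\section{Examples}
\subsection{Optimality of the integral test}
We prove the second part of Theorem \ref{speed}. Let $q$ be a large odd integer depending only on $n$. Choose nested cubical grids of side $q^l$, $l\ge0$, in uniformly random position. Select each cube of level $l$ independently with probability $\beta_l:=\beta(q^{2l})$, and draw in it the concentric sphere of radius $q^l/4$. Erase a sphere if its cube meets a drawn sphere of higher level. A given cube meets the sphere which is $j$ levels higher with probability at most $Cq^{-j}$. So for large $q$ a sphere is erased with probability at most $\frac12$.

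The remaining spheres are disjoint. Let them shrink by mean curvature, and give independent uniform labels to the regions between them. This is a stationary grain flow, and a network flow if $n=1$. Only levels with $q^{2l}>32nt$ are present at time $t$. Hence for $t\ge1$,
\[
e(t)\le C\sum_{q^{2l}>t}\beta_l\,q^{-l}\le C\beta(t)\,t^{-1/2}.
\]

It remains to show that the grains are bounded. Let $A_l$ be the event that the cube of level $l$ containing the origin is selected and that the origin lies in its central subcube of level $l-1$. The events $A_l$ are independent, and $\sum_l\mathbb P(A_l)=q^{-n-1}\sum_l\beta_l=\infty$. Let $A_l'\subset A_l$ be the event that, in addition, the sphere is not erased. Erasure depends only on higher levels, so $\mathbb P(A_l')\ge\frac12\mathbb P(A_l)$. By the second moment method, infinitely many $A_l'$ occur with positive probability. This is a tail event, so it has probability one. Thus at every time the origin is enclosed by a sphere. By stationarity, almost surely all grains are bounded.
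\hfill{$\Box$}

\subsection{A polycrystal which obeys the parabolic law}
Color the squares of the unit grid $G_0$ like a checkerboard. The diagonals of the black squares form a square grid $G_1$ of side $\sqrt2$. Inside each black square draw a curvilinear quadrilateral which has the symmetries of the square, vertices on the diagonals and interior angles $2\pi/3$. Add the parts of the diagonals which lie outside the quadrilaterals. The result is a regular network, and it can be taken arbitrarily close to $G_0$ as a varifold.

Under the flow the diagonals stay at rest. Each side of a quadrilateral moves in a right-angled sector with fixed contact angles, and it stays in its square by the maximum principle. The enclosed area decreases at the rate $2\pi/3$. By Guo and Hu \cite{GH}, the solution is smooth until the quadrilateral shrinks to the center of the square. At that moment the network is $G_1$, and each white square has grown into a square of $G_1$. We now repeat the construction with $G_1$, and so on.

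Place $G_0$ uniformly at random, label its squares independently, and choose each checkerboard by a fair coin. Let the errors made at the start of the stages tend to zero. The argument of Section 8.2 gives a stationary network flow whose stage $l$ lasts for the time $3\cdot2^l/(2\pi)$.

During stage $l$ we have $e\le C2^{-l/2}$, and the grains have diameter at most $C2^{l/2}$. The network is periodic at this scale. It is also invariant under a rotation through $\pi/2$, which changes the sign of $\psi$. So $\psi$ has integral zero over a period cell, and $\omega(t,R)\le C2^{l/2}e(t)/R$. Therefore $\ell_g,\ell_o\le C/e$, and the hypotheses of Theorem \ref{law}(1) and (3) both hold.

\section{Additional comments}
\subsection{Periodic networks}
A single flow on a flat torus becomes stationary after a uniformly random translation. Expectations are then spatial averages, so \eqref{key} and \eqref{static} are also deterministic inequalities for finite networks. The honeycomb has $\omega=e$ and does not move. It shows that the symmetry assumption in Corollary \ref{iso} cannot be dropped.

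\subsection{Other constructions}
Theorem \ref{speed} and Theorem \ref{law}(3) use only (G1) and (G2), which hold for the flows of \cite{ST}. Inequality \eqref{static} and Theorem \ref{law}(1) use only Brakke's inequality and (N1); compare the description of time slices in \cite{KT2}. We have not proved (N2) for the flows of \cite{KT}, and this is the reason for the construction in Section 7.

\subsection{What remains open}
The limit in Section 8.2 need not preserve ergodicity. So we have not shown that a solution starting from a Poisson--Voronoi tessellation is ergodic and isotropic. By \eqref{order}, a solution which does not coarsen completely has $\E|m(s)|>0$ for a.e.\ large $s$. It would therefore suffice to show that orientational order cannot become long-range in finite time. We have also not excluded that a grain becomes infinite in finite time. By Theorem \ref{law}, the parabolic law for these data is reduced to bounds on $e\ell_o$ and $e\ell_g$. Finally, Lemma \ref{rigid} depends on the fact that curves in a plane must cross, and we have no analogue of Theorem \ref{main} for $n\ge2$.

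\begin{thebibliography}{99}
\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, {\em Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.
\bibitem{Brakke} K. A. Brakke, {\em The motion of a surface by its mean curvature}, Princeton University Press, 1978.
\bibitem{BT} J. E. Burke, D. Turnbull, {\em Recrystallization and grain growth}, Progr. Metal Phys. {\bf 3} (1952), 220--292.
\bibitem{EES} M. Elsey, S. Esedo\=glu, P. Smereka, {\em Diffusion generated motion for grain growth in two and three dimensions}, J. Comput. Phys. {\bf 228} (2009), 8015--8033.
\bibitem{ES} M. Elsey, D. Slep\v cev, {\em Mean-curvature flow of Voronoi diagrams}, J. Nonlinear Sci. {\bf 25} (2015), 59--85.
\bibitem{GMP} M. G\"o\ss wein, J. Menzel, A. Pluda, {\em Existence and uniqueness of the motion by curvature of regular networks}, Interfaces Free Bound. {\bf 25} (2023), 109--154.
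\bibitem{GH} J.-S. Guo, B. Hu, {\em On a two-point free boundary problem}, Quart. Appl. Math. {\bf 64} (2006), 413--431.
\bibitem{HLN} M. Herrmann, P. Lauren\c cot, B. Niethammer, {\em Self-similar solutions to a kinetic model for grain growth}, J. Nonlinear Sci. {\bf 22} (2012), 399--427.
\bibitem{Ilm} T. Ilmanen, {\em Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. {\bf 108} (1994), no. 520.
\bibitem{INS} T. Ilmanen, A. Neves, F. Schulze, {\em On short time existence for the planar network flow}, J. Differential Geom. {\bf 111} (2019), 39--89.
\bibitem{KT} L. Kim, Y. Tonegawa, {\em On the mean curvature flow of grain boundaries}, Ann. Inst. Fourier {\bf 67} (2017), 43--142.
\bibitem{KT2} L. Kim, Y. Tonegawa, {\em Existence and regularity theorems of one-dimensional Brakke flows}, Interfaces Free Bound. {\bf 22} (2020), 505--550.
\bibitem{Kohn} R. V. Kohn, {\em Energy-driven pattern formation}, International Congress of Mathematicians (Madrid, 2006), Vol. I, 359--383.
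\bibitem{KO} R. V. Kohn, F. Otto, {\em Upper bounds on coarsening rates}, Comm. Math. Phys. {\bf 229} (2002), 375--395.
\bibitem{LT} T. Laux, K. Takasao, {\em Convergence of a vector-valued Allen--Cahn system to Brakke's multiphase mean curvature flow}, arXiv:2608.26842.
\bibitem{Maggi} F. Maggi, {\em Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.
\bibitem{MNPS} C. Mantegazza, M. Novaga, A. Pluda, F. Schulze, {\em Evolution of networks with multiple junctions}, arXiv:1611.08254.
\bibitem{MLMS} J. K. Mason, E. A. Lazar, R. D. MacPherson, D. J. Srolovitz, {\em Geometric and topological properties of the canonical grain-growth microstructure}, Phys. Rev. E {\bf 92} (2015), 063308.
\bibitem{Morgan} F. Morgan, {\em Soap bubbles in $\R^2$ and in surfaces}, Pacific J. Math. {\bf 165} (1994), 347--361.
\bibitem{Mu1} W. W. Mullins, {\em Two-dimensional motion of idealized grain boundaries}, J. Appl. Phys. {\bf 27} (1956), 900--904.
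\bibitem{Mu2} W. W. Mullins, {\em The statistical self-similarity hypothesis in grain growth and particle coarsening}, J. Appl. Phys. {\bf 59} (1986), 1341--1349.
\bibitem{NNS} S. Nanda, C. M. Newman, D. L. Stein, {\em Dynamics of Ising spin systems at zero temperature}, Amer. Math. Soc. Transl. Ser. 2 {\bf 198} (2000), 183--194.
\bibitem{NH} D. R. Nelson, B. I. Halperin, {\em Dislocation-mediated melting in two dimensions}, Phys. Rev. B {\bf 19} (1979), 2457--2484.
\bibitem{Sch} B. Schweinhart, {\em Limits of embedded graphs, and universality conjectures for the network flow}, preprint, 2016.
\bibitem{ST} S. Stuvard, Y. Tonegawa, {\em On the existence of canonical multi-phase Brakke flows}, Adv. Calc. Var. {\bf 17} (2024), 33--78.
\end{thebibliography}
\end{document}
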